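\documentclass{amsart}
\usepackage{amssymb}

\title[Subconvexity in coprime degrees]{Subconvexity for Rankin--Selberg $L$-functions of coprime degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M41, 11F66, 11F70}

\newtheorem{Th}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
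\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
Let $\si$ and $\pi$ be cuspidal automorphic representations of $GL_m$ and $GL_n$ over a number field, where $m$ and $n$ are coprime. We prove a subconvex bound for $L(1/2,\si\times\pi\otimes\chi)$ as $\chi$ runs through the Hecke characters of finite order, with no restriction on the conductor (Theorem~\ref{Th1}). It follows from a bound in which $\pi$ itself varies among forms of principal congruence level $\fq$ and conductor about $\fq^n$ (Theorem~\ref{Th2}). The proof amplifies a period of two Eisenstein series. Its local input is an almost orthogonality estimate that treats primes and prime powers alike.
\end{abstract}

\maketitle

\section{Introduction}

The approximate functional equation of Harcos \cite{Ha} writes the central value of a principal $L$-function of analytic conductor $C$ as two sums of length about $\sqrt C$. Estimating the terms by their absolute values gives the convexity bound $C^{1/4+\ep}$. The subconvexity problem, which motivates that formula and is surveyed in \cite{IS}, asks for a smaller exponent. A basic test case is that of a fixed $L$-function twisted by characters of growing conductor.

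Burgess \cite{Bu} solved this case for $GL_1$, and Duke, Friedlander and Iwaniec \cite{DFI} for $GL_2$. Michel and Venkatesh \cite{MV} treated $GL_2$ and $GL_2\times GL_2$ over number fields. For prime conductors Munshi \cite{Mu} reached $GL_3$ and Sharma \cite{Shar} reached $GL_3\times GL_2$. Munshi's theorem was recently extended to number fields by Berta \cite{Be} and Schumacher \cite{Sc}. In arbitrary rank, Nelson \cite{Ne2} settled the $t$-aspect for principal $L$-functions over $\mathbb{Q}$. Nelson \cite{Ne1}, Marshall \cite{Ma}, and Hu and Nelson \cite{HN} obtained bounds on $U_{n+1}\times U_n$ in the spectral aspect and for even conductor exponents. Twists of prime conductor on $GL_n$, $n\geq4$, are singled out in \cite[\S1.2]{HN} as an essential case left open.

Here we solve the twist problem for $GL_m\times GL_n$ whenever $m$ and $n$ are coprime, for all conductors and over any number field (Theorem~\ref{Th1}). We also allow one of the two forms to vary in the level aspect (Theorem~\ref{Th2}).

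We choose $a,b$ with $mb=na+1=r$ and induce $b$ copies of $\si$ to $GL_r$ and $a$ copies of $\pi$ to $GL_{r-1}$. The period of the two Eisenstein series is roughly the $ab$-th power of our $L$-value, and Cauchy--Schwarz recovers the convexity bound. The plan of amplifying such a period is Nelson's \cite{Ne1,Ne2}, following \cite{DFI,MV}. So are the use of wave packets, of temperedness on $GL_{r-1}$, of the center of $GL_{r-1}$, and of Rankin--Selberg unfolding to measure mass in the cusp. Two steps are different. We replace the volume bounds of \cite{Ne1,HN} by an operator norm estimate over finite rings, proved by an averaging argument in the spirit of Kloosterman's treatment of his sums. We also control the cusp on the larger group, where the same estimate supplies the decay. Of the Ramanujan conjecture we need only the approximation due to Luo, Rudnick and Sarnak \cite{LRS}.

\section{Statement of results}

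Let $F$ be a number field of degree $d$, and let $m,n$ be coprime positive integers. Let $\si$ and $\pi$ be irreducible cuspidal automorphic representations of $GL_m$ and $GL_n$ over $F$ with unitary central characters. Archimedean factors are omitted from all $L$-functions.

\begin{Th}\label{Th1}
There is $\de=\de(m,n,d)>0$ such that for every unitary Hecke character $\chi$ of $F$, of conductor $\fq$ say,
\[L(1/2,\si\times\pi\otimes\chi)\ll(\Nm\fq)^{mn/4-\de}.\]
The implied constant depends only on $F$, $\si$, $\pi$ and $\chi_\infty$. In particular, the bound is uniform over all $\chi$ of finite order.
\end{Th}

\noindent{\bf Remark 1.} The analytic conductor has size $(\Nm\fq)^{mn}$, so the convexity exponent is $mn/4$. Any fixed point of the critical line is covered as well, since we may multiply $\chi$ by $|\cdot|^{it}$.

\begin{Cor}\label{Cor1}
For every $m$, and every Hecke character $\chi$ of finite order and conductor $\fq$,
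\[L(1/2,\si\otimes\chi)\ll_{F,\si}(\Nm\fq)^{m/4-\de}.\]
\end{Cor}

Let $\fp$ be a prime ideal and $k\geq1$. Let $K_l(\fp^k)$ be the principal congruence subgroup of $K_l=GL_l(\OO_\fp)$, and let $\psi'$ be a character of $F_\fp$ that is trivial on $\fp^k$ but not on $\fp^{k-1}$. We say that a generic irreducible representation of $GL_l(F_\fp)$ has \emph{Whittaker level} $\fp^k$ if its $\psi'$-Whittaker model contains a $K_l(\fp^k)$-invariant function $W$ with $W(1)\neq0$. This does not depend on the choice of $\psi'$, and we do not require $k$ to be minimal.

\begin{Th}\label{Th2}
Let $\fq$ and $\fr$ be coprime ideals such that $\si$ and $\pi$ are unramified at the primes not dividing $\fq\fr$. Assume that
\begin{itemize}
\item[(a)] for $\fp^k\parallel\fq\fr$, both $\si_\fp$ and $\pi_\fp$ have Whittaker level $\fp^k$;
\item[(b)] for $\fp^k\parallel\fq$, the pair $\si_\fp\times\pi_\fp$ has $L$-factor $1$ and conductor $\fp^{mnk}$.
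\end{itemize}
Then, with some $\de=\de(m,n,d)>0$,
\[L(1/2,\si\times\pi)\ll(\Nm\fq)^{mn/4-\de}.\]
The implied constant depends only on $F$, $\si$, $\pi_\infty$ and $\fr$.
\end{Th}

\begin{Cor}\label{Cor2}
Let $\fq$ be coprime to $(2n)!$ and to the conductor of $\si$. If $\pi$ has conductor $\fq^n$ and a nonzero vector fixed by the principal congruence subgroup of level $\fq$, then
\[L(1/2,\si\times\pi)\ll_{F,\si,\pi_\infty}(\Nm\fq)^{mn/4-\de}.\]
\end{Cor}

\noindent{\bf Remark 2.} The conductor $\fq^n$ is the largest possible at this level. We obtain nothing when the conductor drops substantially, when $m$ and $n$ have a common factor, or in the Archimedean aspect. The exponent $\de$ could be computed from the proof, but it would be small.

\section{Proof of Theorem~\ref{Th1} and the corollaries}

We deduce these statements from Theorem~\ref{Th2}. Let $N_l$ be the upper triangular unipotent subgroup of $GL_l$, and put $\psi'(u)=\psi'(\sum u_{i,i+1})$ for $u\in N_l$. On $N_l(\OO_\fp)$ this character extends to a character $\psi'$ of the group
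\[J_l=N_l(\OO_\fp)K_l(\fp^k)\]
that is trivial on $K_l(\fp^k)$.

We claim that $\rho\otimes\chi_\fp$ has Whittaker level $\fp^k$ whenever the generic representation $\rho$ and the character $\chi_\fp$ have conductors dividing $\fp^k$. The twist is harmless, as $\chi_\fp\circ\det$ is trivial on $K_l(\fp^k)$. Let $W_0$ be the newvector of $\rho$ for an unramified additive character, so that $W_0(1)\neq0$ \cite{JPS1}. With a uniformizer $\varpi$ and $y=\diag(\varpi^{-k(l-1)},\dots,\varpi^{-k},1)$, the function $W_0(ygy^{-1})$ lies in a $\psi'$-Whittaker model. It is fixed by the lower triangular matrices in $K_l(\fp^k)$. Its average against $\overline{\psi'}$ over $N_l(\OO_\fp)$ therefore transforms by $\psi'$ under $J_l$, and has the same value at $1$. This proves the claim.

Now consider the pair $\si$, $\pi\otimes\chi$. At a prime where $\chi$ is ramified but $\si$ and $\pi$ are not, (a) and (b) hold with $k$ the conductor exponent of $\chi_\fp$. At the finitely many primes where $\si$ or $\pi$ is ramified, the same is true once this exponent exceeds some $k_0$, by the stability of local factors under highly ramified twists \cite{JS}. If it does not exceed $k_0$, we put $\fp^{k_0}$ into $\fr$, and (a) holds there provided $k_0$ is large. Only finitely many $\fr$ occur, so Theorem~\ref{Th1} follows. Corollary~\ref{Cor1} is the case $n=1$.

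For Corollary~\ref{Cor2} we use a theorem of Assing, Blomer and Nelson \cite[\S1.3]{ABN}: in residue characteristic greater than $2n$, a generic irreducible representation of $GL_n(F_\fp)$ with a nonzero $K_n(\fp^k)$-fixed vector has Whittaker level $\fp^k$. This gives (a). Write $\pi_\fp$ as induced from essentially square-integrable blocks. They have depth at most $k-1$, so a block of size $l$ has conductor exponent at most $lk$ \cite{LR}, and by hypothesis equality holds for every block. A block with nontrivial $L$-factor has exponent $l-1$. Hence $L(s,\pi_\fp)=1$, and (b) follows because $\si_\fp$ is unramified.\qed

\section{Proof of Theorem~\ref{Th2}}

Condition (a) is preserved by complex conjugation. We may therefore replace $\pi$ by $\tilde\pi$ and bound $L(s)=L(s,\si\times\tilde\pi)$, with (b) referring to this pair. Enlarging $\fr$, we assume that $\fn=\fq\fr$ is divisible by every prime dividing the different. Let $q=\Nm\fq$ be large. Then $L(s)$ is entire, since (b) prevents $\pi$ from being a twist of $\si$ by $|\det|^{it}$. Fix $a,b\geq1$ with $mb=na+1$ and put
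\[r=mb,\quad G=GL_r,\quad H=GL_{r-1},\quad M=\tfrac{r(r-1)}2,\quad M'=\tfrac{(r-1)(r-2)}2.\]
Thus $abmn=2M$. We embed $H$ in the upper left corner of $G$. We write $Z$ for the center of $G$, $P_l$ for the mirabolic subgroup of $GL_l$, and
\[[G]=Z(\Ad)G(F)\backslash G(\Ad),\qquad[H]=H(F)\backslash H(\Ad),\qquad e=\diag(0,\dots,0,1).\]
The letter $B$ denotes a constant depending only on $m,n,d$, not always the same. A product of bounded factors over $\fp\mid\fn$ is $O(q^\ep)$. A subscript $\fn$ on an $L$-function selects the Euler factors at $\fn$, and a superscript removes them.

We use two known estimates. By Li \cite{Li} and the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{eq1}
L(s)\ll\bigl(q(1+|s|)^d\bigr)^{mn(1-\Re s)/2+\ep},\qquad0\leq\Re s\leq1,
\end{equation}
and $tL^\fn(1+t,\pi\times\tilde\pi)\ll q^\ep$ for bounded imaginary $t$. By \cite{LRS}, and by \cite{MS} at ramified primes, the local exponents of a cusp form on $GL_l$ are at most $1/2-1/(l^2+1)$. In particular
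\begin{equation}\label{eq2}
L_\fn(s,\si\times\tilde\si)^{\pm1}\ll q^\ep,\qquad\Re s\geq1-1/(m^2+1).
\end{equation}

The argument rests on three propositions, proved in the later sections. Let $s=(s_1,\dots,s_b)$ with $\sum s_i=0$, and $t=(t_1,\dots,t_a)$. Let $\Pi_s$ and $\Sigma_t$ be the representations of $G$ and $H$ obtained by normalized induction from $\bigotimes\si|\det|^{s_i}$ and $\bigotimes\pi|\det|^{t_j}$. We realize them on spaces independent of $s$ and $t$ by restriction to the maximal compact subgroups. For imaginary parameters their local components are irreducible, unitary and generic. The invariant norm of such a representation of $GL_l$ is proportional to the $L^2$-norm of its Whittaker functions on $N_{l-1}\backslash GL_{l-1}$ \cite{Ber,Ba}, which we call the Kirillov norm. At finite places the image of $K_{l-1}$ gets volume $1$.

Let $\fp^k\parallel\fn$, $p=\Nm\fp$ and $\iota_l=[K_l:J_l]\asymp p^{kl(l+1)/2}$. For a matrix or vector $x$, let $\|x\|_\fp$ be the largest normalized absolute value of an entry.

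\begin{Prop}\label{Prop1}
{\rm(i)} Up to a scalar, $\Pi_{s,\fp}$ has a unique unit vector $v_0$ that transforms by $\psi'$ under $J_r$. Its $\psi'$-Jacquet integral, restricted to $P_r$, is nonzero, independent of $s$, and supported on $N_r(J_r\cap P_r)$. There is a vector $u_0\in\Sigma_{t,\fp}$ with the analogous properties.

{\rm(ii)} The spans $V_\fp$ of $K_rv_0$ and $U_\fp$ of $K_{r-1}u_0$ have dimensions $O(p^{kM})$ and $O(p^{kM'})$.

{\rm(iii)} The $K_{r-1}$-equivariant map $R_\fp:U_\fp\to V_\fp$ given by
\[R_\fp u=(\iota_{r-1}\iota_{r-2})^{1/2}\int_{K_{r-1}}\langle u,\ka u_0\rangle\,\ka v_0\,d\ka\]
has norm at most $1$. If $\fp\mid\fq$, then for all $\ka\in K_r$,
\[\|R_\fp^*\ka R_\fp\|\ll\bigl(p^k\,\|[e,\ka e\ka^{-1}]\|_\fp\bigr)^{-1/12}.\]
Here $[x,y]=xy-yx$, and the implied constants depend only on $r$ and $d$.
\end{Prop}

Let $V,U,v_0,u_0,R$ now denote the tensor products over $\fp\mid\fn$. The group $K=\prod_\fp GL_r(\OO_\fp)$ acts on $V$ through its components at $\fn$, and
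\begin{equation}\label{eq3}
\|R^*\ka R\|\ll q^\ep\Bigl(q\prod_{\fp\mid\fq}\|[e,\ka e\ka^{-1}]\|_\fp\Bigr)^{-1/12},\qquad\ka\in K.
\end{equation}

Consider functions $\Phi:G(F)\backslash G(\Ad)\to V$ and $\Psi:[H]\to U$ such that $\Phi$ has a unitary central character and
\[\Phi(g\ka)=\ka^{-1}\Phi(g)\quad(\ka\in K),\qquad\Psi(h\ka)=\ka^{-1}\Psi(h)\quad(\ka\in K\cap H(\Ad)).\]
Let $\|\Phi\|$ and $\|\Psi\|$ be their $L^2$-norms. Using the standard adelic norm of row vectors, put
\[\hgt_0(g)=\max_{0\neq x\in F^r}\frac{|\det g|^{1/r}}{|xg|},\qquad\hgt(g)=\max\bigl(\hgt_0(g),\hgt_0({}^tg^{-1})\bigr)\gg1,\]
and let $\|\Phi\|_*^2=\int_{[G]}\|\Phi(g)\|^2\hgt(g)^r\,dg$. Fix a compact neighborhood $\Omega$ of $1$ in $G(F_\infty)$, so small that $\om^{-1}e\om\cdot\om'^{-1}e\om'$ has nonzero trace for all $\om,\om'\in\Omega^2$. For a fixed smooth function $f$ supported in $\Omega$ we define the period
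\[\PP(\Phi,\Psi)=\int_{[H]}\int_\Omega f(\om)\,\langle R\Psi(h),\Phi(h\om)\rangle\,d\om\,dh.\]

For a prime $\fl\nmid\fn$ and an integer vector $\mu$, let $T_{\fl,\mu}$ be the Hecke operator of the double coset of $\diag(\varpi^{\mu_i})$, divided by $\Nm\fl^{\sum_{i<j}|\mu_i-\mu_j|/2}$. An \emph{amplifier of length} $X$ is an average $T$, over the primes $\fl\nmid\fn$ with $X\leq\Nm\fl\leq2X$, of operators $x_\fl T_{\fl,\mu(\fl)}$ on $G$. Here $|x_\fl|=1$, and $\mu(\fl)$ is either $(1,0,\dots,0)$ or $(1,0,\dots,0,-1)$. We always take $X$ to be a fixed positive power of $q$.

\begin{Prop}\label{Prop2}
Suppose that $\Psi$ is a superposition of Hecke eigenfunctions whose Satake parameters at each $\fl\nmid\fn$ have moduli between $\Nm\fl^{-\theta}$ and $\Nm\fl^\theta$, where $\theta=1/2-1/(n^2+1)$. Then, for some $\de_0=\de_0(m,n,d)>0$ and every amplifier $T$ of length $X$,
\[\PP(T\Phi,\Psi)\ll\bigl(X^{-\de_0}\|\Phi\|+X^Bq^{-\de_0}\|\Phi\|_*\bigr)\|\Psi\|.\]
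\end{Prop}

We apply this to wave packets of Eisenstein series. Let $\psi$ be the standard character of $F\backslash\Ad$. For $\fp\mid\fn$ write $\psi'(x)=\psi_\fp(c_\fp x)$, and put
\[Q=\prod_{\fp\mid\fn}|c_\fp|_\fp\asymp q,\qquad s_{ij}=s_i-s_j,\qquad\ell(s)=\frac{m^2}2\sum_{i<j}s_{ij}.\]
Fix unit vectors $v_\infty\in\Pi_{s,\infty}$ and $u_\infty\in\Sigma_{t,\infty}$, finite under the maximal compact subgroups. For $v\in V$, let $E(g,v,s)$ be the Eisenstein series of the section with components $v_\infty$, $v$, and the normalized spherical vectors outside $\fn$. Define $E'(h,u,t)$ on $H$ in the same way. With integrals over imaginary $s$ and $t$, put
\begin{align*}
\ph_v(g)&=\int\be(s)\,Q^{\ell(s)}\prod_{i<j}\bigl\{P(s_{ij})L(1+s_{ij},\si\times\tilde\si)L_\fn(1-s_{ij},\si\times\tilde\si)\bigr\}E(g,v,s)\,ds,\\
\ph'_u(h)&=\int\be'(t)\prod_{i<j}\bigl\{t_{ij}L^\fn(1+t_{ij},\pi\times\tilde\pi)\bigr\}E'(h,u,t)\,dt.
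\end{align*}
Here $P$ is a polynomial, $\be$ is entire and rapidly decreasing in vertical strips, and $\be'$ is square-integrable and supported where all $|t_{ij}|\leq3$. If $b=1$ there is no $s$-integral. We define $\Phi_\be$ and $\Psi$ by
\[\ph_v(g)=\langle v,\Phi_\be(g)\rangle,\qquad\ph'_u(h)=\langle u,\Psi(h)\rangle.\]
The function $\Psi$ satisfies the hypothesis of Proposition~\ref{Prop2}. By Langlands' Plancherel formula \cite{MW} and Proposition~\ref{Prop1}(ii),
\begin{equation}\label{eq4}
\|\Psi\|\ll q^{M'/2+\ep}\|\be'\|_2.
\end{equation}

\begin{Prop}\label{Prop3}
There are a nonzero polynomial $P$ and a constant $B_0$, depending only on $\si$, $r$ and $v_\infty$, such that
\begin{align*}
\|\Phi_\be\|&\ll q^{M/2+\ep}\sup_{\Re s=0}(1+|s|)^{B_0}|\be(s)|,\\
\|\Phi_\be\|_*&\ll q^{M/2+\ep}\sup_{|\Re s_i|\leq r}(1+|s|)^{B_0}|\be(s)|.
\end{align*}
\end{Prop}

We denote the two suprema by $\|\be\|$ and $\|\be\|_*$. To choose the Archimedean data we need a simple observation.

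\begin{Lemma}\label{Lemma1}
There is an element $D$ of the enveloping algebra of $P_r(F_\infty)$ such that $(DW)(h)=|\det h|^2W(h)$ for all smooth Whittaker functions $W$ and all $h\in H(F_\infty)$.
\end{Lemma}

\noindent\emph{Proof.} The trace pairing identifies the dual of the Lie algebra of $P_r$ with pairs $(A,\eta)$, where $A$ is a square matrix and $\eta$ a row, both of size $r-1$. The determinant with rows $\eta,\eta A,\dots,\eta A^{r-2}$ has degree $M$ and transforms under $P_r$ by $\det$. So does its symmetrization $D_0$ in the enveloping algebra. Expand $D_0$ in monomials with the positive root vectors on the left. A monomial contributes to $(D_0W)(1)$ only if all its positive roots are simple. Since the weight $\det$ has height $M$, such a monomial is a product of exactly $M$ simple root vectors. Hence $(D_0W)(1)=cW(1)$. We have $c\neq0$, because the determinant is $\pm1$ when $A$ is the lower nilpotent Jordan block and $\eta=(0,\dots,0,1)$. By equivariance $D_0$ acts as multiplication by $c\det$. We take for $D$ a multiple of the product of the $D_0^2$ over the complex embeddings of $F$.\qed

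\medskip

Let $W_s$ and $W'_t$ be the Jacquet integrals of $v_\infty$ and $u_\infty$. We take $f=D^\nu*f_1$, where $f_1$ is smooth and supported in $\Omega$ and $\nu$ is a large integer. The Archimedean zeta integral is then
\[Z(s,t)=\int_{N_{r-1}(F_\infty)\backslash H(F_\infty)}(\Pi_s(f_1)W_s)(h)\,\overline{W'_t(h)}\,|\det h|^{2\nu}\,dh.\]
For large $\nu$ it converges and is holomorphic in $(s,\overline t)$ when all real parts are less than $1$ in modulus. It is not identically zero for suitable $v_\infty,u_\infty$ and for $f_1$ close to the Dirac mass \cite{Ja}. These choices depend only on $\si_\infty$ and $\pi_\infty$.

For imaginary $s$ the Jacquet integral is, up to a constant depending on the measures, an isometry for the Kirillov norm \cite[Appendix A]{FLO}. Polynomials in the last row of $h$ act on $W_s$ through the enveloping algebra. Cauchy--Schwarz therefore bounds $Z(s,t)$ by a Sobolev norm of $v_\infty$ times the square root of a convergent Rankin--Selberg integral of $|W_t'|^2$. Hence $Z(s,t)$ grows polynomially for imaginary $s$, locally uniformly in the $t_{ij}$. The same holds after inserting $|\det h|^w$ with $\Re w\geq0$ bounded.

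We now compute the period. Left translation by $y_l=\diag(c_\fp^{l-1},\dots,c_\fp,1)$ turns $\psi_\fp$-Whittaker functions into $\psi'$-Whittaker functions. In the Jacquet integral for $\Pi_{s,\fp}$ this change of variable produces a constant times $|c_\fp|^{-\ell(s)}$. By the Casselman--Shalika formula \cite{Sh2}, the Whittaker coefficient of $E(\cdot,v_0,s)$ on $P_r(\Ad)$ is thus
\begin{equation}\label{eq5}
c_\si\,Q^{-\ell(s)}\prod_{i<j}L^\fn(1+s_{ij},\si\times\tilde\si)^{-1}\cdot W_s\prod_{\fp\mid\fn}W_\fp\prod_{\fp\nmid\fn}W^0_{s,\fp}.
\end{equation}
Here $W^0_{s,\fp}$ is spherical with value $1$ at the identity, and $W_\fp$ is independent of $s$ and has Kirillov norm $1$. The unitarity of the Jacquet integrals and the Rankin--Selberg formula for the Petersson norm \cite[\S4]{LM} give
\[|c_\si|^{-2}=q^{o(1)}\bigl(\operatorname*{res}_{z=1}L^\fn(z,\si\times\tilde\si)\bigr)^b.\]
So $|c_\si|=q^{o(1)}$. The analogous formula for $E'(\cdot,u_0,t)$ involves functions $W'_\fp$ and a constant $|c_\pi|\gg q^{-\ep}$.

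On $GL_l$, the function of Proposition~\ref{Prop1}(i), normalized to have value $1$ at $y_l$, has squared Kirillov norm $\nu_l=|c_\fp|^{-l(l-1)(l-2)/6}\iota_{l-1}^{-1}$. On $H$ the function $W_\fp$ is supported on $N_{r-1}c_\fp y_{r-1}K_{r-1}(\fp^k)$, where $W_\fp\overline{W'_\fp}$ is constant. The local zeta integral at $\fp\mid\fn$ therefore has modulus
\begin{equation}\label{eq6}
(\nu_r/\nu_{r-1})^{1/2}\asymp p^{-kM/2}.
\end{equation}

Put $\ph(g)=\int f(\om)\ph_{v_0}(g\om)\,d\om$, a function of uniformly moderate growth. By the definition of $R$,
\[\PP(\Phi_\be,\Psi)=\prod_{\fp\mid\fn}(\iota_{r-1}\iota_{r-2})^{1/2}\int_{[H]}\ph(h)\,\overline{\ph'_{u_0}(h)}\,dh.\]
Apply Lemma~\ref{Lemma2} below at one prime dividing $\fq$, after left translation by $y_r$. It shows that all degenerate terms in the Fourier expansion of $\ph$ along $P_r$ vanish on $P_r(\Ad)$. So $\ph$ has there the Whittaker expansion of a cusp form, and the integral unfolds as for cusp forms.

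More precisely, let $\ph'_{u_0}$ be a finite sum of products of a test function of $|\det h|$ with a wave packet over a compact part of $\sum t_j=0$. The corresponding $\be'$ are dense in $L^2$. Write each test function as a Mellin integral of $|\det h|^w$. For large $\Re w$ the unfolding converges absolutely and yields an Euler product. We then move to $\Re w=0$, using (\ref{eq1}) and the polynomial growth of $Z$. By (\ref{eq5}) and (\ref{eq6}) the result is
\[\PP(\Phi_\be,\Psi)=\iint c(t)\,\be(s)\,\overline{\be'(t)}\,\LL(s,t)\,ds\,dt,\]
where $c(t)$ has constant modulus $\gg q^{M'/2-\ep}$ and
\[\LL(s,t)=Z(s,t)\prod_{i<j}P(s_{ij})\prod_{i<j}t_{ij}\prod_{i\neq j}L_\fn(1+s_{ij},\si\times\tilde\si)\prod_{i,j}L^\fn(1/2+s_i-t_j).\]

An amplifier $T$ acts on $E(\cdot,v,s)$ by an entire function $A(s)$, which is $O(X^B)$ for $|\Re s_i|\leq r$. Thus $\Phi_{A\be}$ is the image of $\Phi_\be$ under the amplifier with conjugate coefficients. Let $\mathcal S$ and $\mathcal T$ be the sets of imaginary $s$ and $t$ with all coordinates of modulus at most $1$. Propositions~\ref{Prop2} and~\ref{Prop3}, the bound (\ref{eq4}), and duality in $\be'$ give
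\begin{equation}\label{eq7}
\Bigl\|\int A(s)\be(s)\LL(s,\cdot)\,ds\Bigr\|_{L^2(\mathcal T)}\ll q^{M/2+\ep}\bigl(X^{-\de_0}\|\be\|+X^Bq^{-\de_0}\|\be\|_*\bigr).
\end{equation}

Next we isolate a point $s^0\in\mathcal S$. If $T_{\fl,(1,0,\dots,0)}$ has eigenvalue $\la_\fl$ on $\Pi_{s^0}$, then $T_{\fl,(1,0,\dots,0,-1)}$ has eigenvalue $|\la_\fl|^2-\sum_{i=0}^{r-1}\Nm\fl^{-i}$. One of the two has modulus at least $1/2$, so we can choose $T$ with $A(s^0)\geq1/2$. For a large parameter $\la$ take
\[\be(s)=\prod_{i<b}\exp(\la z_i^2)\frac{\sinh(\la z_i)}{z_i},\qquad z_i=s_i-s_i^0.\]
Then $\|\be\|\ll\la^B$ and $\|\be\|_*\ll\exp(B\la)$.

Let $\rho=1/(4b(m^2+1))$. Since $\sum s_i=0$, the bounds (\ref{eq1}) and (\ref{eq2}) give $\LL(s,t)\ll q^{M/2+\ep}$ on the polydisc $|z_i|\leq\rho$, for $t\in\mathcal T$. For all imaginary $s$ the same bound holds up to a polynomial factor in $s$. We truncate the integral in (\ref{eq7}) to $|z_i|\leq\rho$ and treat one variable at a time. Split $\sinh$ into two exponentials and move each to the semicircle $|z|=\rho$ on which it is small. There $\Re z^2-|\Re z|\leq-\rho^2$. We pick up the residue at $z=0$ once, so for a constant $c_b>0$,
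\[\int A(s)\be(s)\LL(s,t)\,ds=c_bA(s^0)\LL(s^0,t)+O\bigl(q^{M/2+\ep}(\la X)^B\exp(-\la\rho^2)\bigr).\]
We choose $\exp(\la)$ to be a small power of $q$, and then $X$ to be a much smaller power. With some $\de_1=\de_1(m,n,d)>0$ we obtain
\[\|\LL(s^0,\cdot)\|_{L^2(\mathcal T)}\ll q^{M/2-\de_1},\qquad s^0\in\mathcal S.\]

By Jensen's inequality, the mean of $\log|\LL|$ over $\mathcal S\times\mathcal T$ is at most $(M/2-\de_1)\log q+O(1)$. The first three factors of $\LL$ form a fixed nonzero real analytic function, so their logarithm has mean $O(1)$. The Euler factors of $L(s)$ at $\fr$ also contribute $O(1)$, those at $\fq$ are trivial, and (\ref{eq2}) handles the fourth factor. By (\ref{eq1}), for a suitable constant $C_0$ the subharmonic function
\[u(z)=\log|L(1/2+z)|-\bigl(mn(1/4-\Re z/2)+\ep\bigr)\log q-C_0\]
is nonpositive on the rectangle $|\Re z|<1/4$, $|\Im z|<3$. As $abmn/4=M/2$, one of the functions $u(s_i-t_j)$ has mean at most $-(\de_1/2ab)\log q$. The variable $\Im(s_i-t_j)$ has density at most $1$ and lies in $[-2,2]$. Hence
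\[\int_{-2}^2u(i\tau)\,d\tau\leq-\frac{\de_1}{2ab}\log q.\]
By the Riesz decomposition, $-u$ is the sum of a nonnegative harmonic function and a Green potential. The Green function $\mathcal G$ of the rectangle satisfies $\int_{-2}^2\mathcal G(i\tau,\zeta)\,d\tau\ll\mathcal G(0,\zeta)$. This follows from the integrability of the logarithm when $\zeta$ is near the segment, and from Harnack's inequality otherwise. Applying Harnack's inequality to the harmonic part too, we get $-u(0)\gg-\int_{-2}^2u(i\tau)\,d\tau$ with an absolute constant. This proves Theorem~\ref{Th2}, subject to the three propositions.\qed

\section{Proof of Proposition~\ref{Prop1}}

We work over $F_\fp$ and drop the subscript $\fp$. For a column $\xi$ and a row $\eta$ put
\[u^+(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad u^-(\eta)=\begin{pmatrix}1&0\\\eta&1\end{pmatrix}.\]
We write $\mathrm{row}(h)$ for the last row of $h$. For $0\leq j<l$, let $N_{l,j}$ be the unipotent radical of type $(j,1,\dots,1)$ in $GL_l$, with the character $\psi'_j(u)=\psi'(\sum_{i>j}u_{i,i+1})$. The next lemma is the familiar argument of Gelfand and Kazhdan, and the vectors $v_0$ are variants of Howe's.

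\begin{Lemma}\label{Lemma2}
Let $W$ be a function on $P_l$ with $W(ug\ka)=\psi'_j(u)\psi'(\ka)W(g)$ for $u\in N_{l,j}$ and $\ka\in J_l\cap P_l$. If $j>0$, then $W=0$. If $j=0$, then $W$ is supported on $N_l(J_l\cap P_l)$.
\end{Lemma}

\noindent\emph{Proof.} Let $l\geq2$ and $W(h)\neq0$ with $h\in GL_{l-1}$. Compare the two sides of $hu^+(\xi)=u^+(h\xi)h$ for $\xi\in\OO^{l-1}$. If $j=l-1$, we find that $\psi'$ is trivial on $\OO$, which is false. Otherwise we find $\mathrm{row}(h)\equiv(0,\dots,0,1)$ modulo $\fp^k$, so that $h\in P_{l-1}K_{l-1}(\fp^k)$. Now use induction on $l$.\qed

\medskip

\noindent\emph{Proof of} (i). Averaging the function in (a) over $N_m(\OO)$ gives a Whittaker function $W^\si$ that transforms by $\psi'$ under $J_m$ and has $W^\si(1)\neq0$. Let $\mathbf P$ be the inducing parabolic, $\mathbf U$ its radical, and $w$ the block antidiagonal permutation matrix. The group $w^{-1}\mathbf Pw\cap J_r$ is generated by $J_m^b$ and by lower block unipotent matrices in $K_r(\fp^k)$. Hence there is a section supported on $\mathbf PwJ_r$ whose value at $w\ka$, $\ka\in J_r$, is $\psi'(\ka)(W^\si)^{\otimes b}$. Its Jacquet integral at $1$ is the integral of the constant $W^\si(1)^b$ over $\mathbf U(\OO)$. Lemma~\ref{Lemma2} gives the support. It also gives uniqueness, because a Whittaker function of $\Pi_0$ is determined by its restriction to $P_r$. The same proof applies to $\Sigma_t$.

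From now on we take $s=t=0$ and identify vectors isometrically with their $\psi'$-Whittaker functions.

\medskip

\noindent\emph{Proof of} (ii). By the uniqueness in (i), $V$ is an irreducible representation of $GL_r(\OO/\fp^k)$. For $k=1$ the bound follows from Green's formula for the character degrees \cite{Gr}. Let $k\geq2$. The group $K_r(\fp^{k-1})$ acts on $V$ through characters $1+Y\mapsto\psi'(\operatorname{tr}AY)$ with equal multiplicities, where $A$ runs over one conjugacy class of matrices modulo $\fp$. This class has $O(p^{2M})$ elements.

Let $V'\ni v_0$ be the $\psi'$-eigenspace of $N_r(\fp^{k-1})$. It corresponds to those $A$ that have ones on the subdiagonal and zeros below it. The first basis vector is cyclic for such an $A$ and is fixed by $N_r$, so $N_r(\OO/\fp)$ permutes these matrices freely. Therefore $\dim V\ll p^M\dim V'$. The space $V'$ is stable under $K_r(\fp)$. The proof of Lemma~\ref{Lemma2}, with $\xi\in\fp^{k-1}\OO^{l-1}$, shows that its elements are supported on $N_{r-1}K_{r-1}(\fp)$ when restricted to $H$. Hence $\dim V'\leq p^{(k-1)M}$. The same argument applies to $U$.

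\medskip

\noindent\emph{Proof of} (iii). For a column $\xi$, let $E_\xi$ be the projection of $V$ onto the vectors fixed by $u^+(\OO\xi)$. For a row $\eta$ define $E_\eta$ using $u^-(\OO\eta)$. We assume that $\xi$ and $\eta$ are integral.

\begin{Lemma}\label{Lemma3}
We have $\|R\|\leq1$. If {\rm(b)} holds, then
\[\|E_\xi R\|^2\ll(p^k\|\xi\|)^{-1},\qquad\|E_\eta R\|^2\ll(p^k\|\eta\|)^{-1}.\]
\end{Lemma}

\noindent\emph{Proof.} Normalize $v_0(1)$ and $u_0(1)$ to be positive. By (i), $\langle v,v_0\rangle=\iota_{r-1}^{-1/2}v(1)$ for $v\in V$, and $\langle u,u_0\rangle=\iota_{r-2}^{-1/2}u(1)$ for $u\in U$. Consequently
\begin{equation}\label{eq8}
\langle v,Ru\rangle=\int_{K_{r-1}}v(\ka)\overline{u(\ka)}\,d\ka.
\end{equation}
For every $\ka$, the mean of $|u|^2$ on $P_{r-1}(\OO)\ka$ is at most $\|u\|^2$. So the integral of $|u|^2$ over a subset of $K_{r-1}$ defined by a condition on $\mathrm{row}(\ka)$ is at most $\|u\|^2$ times the measure of the subset. In particular $\|R\|\leq1$. If $v=E_\xi v$, then $v(\ka)=0$ unless $\mathrm{row}(\ka)\xi\in\fp^k$. This condition has measure $O((p^k\|\xi\|)^{-1})$, and Cauchy--Schwarz gives the bound for $E_\xi$.

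For $E_\eta$ we use the local functional equation \cite{JPS2}. Put $\tilde v(g)=v(w_r\,{}^tg^{-1})$, with $w_r$ antidiagonal, and define $\tilde u$ similarly. Both are again invariant under the principal congruence subgroups. The map $v\mapsto\tilde v$ is a multiple of an isometry. It is an isometry, since $g\mapsto\tilde v_0(gw_r)$ transforms by $\overline{\psi'}$ under $J_r$ and has value $v_0(1)$ at $1$. By (b) and the choice of $\psi'$, the $\ga$-factor of $\Pi_0\times\tilde\Sigma_0$ is a constant of modulus $1$, and the $L$-factors are trivial. Hence
\[\int_{N_{r-1}\backslash H}v\,\overline u\,|\det|^z\qquad\text{and}\qquad\int_{N_{r-1}\backslash H}\tilde v\,\overline{\tilde u}\,|\det|^{-z}\]
are Laurent polynomials in $p^z$ that agree up to a constant of modulus $1$. On $H$, a $K_r(\fp^k)$-invariant Whittaker function vanishes unless the Iwasawa coordinates satisfy $|y_1|\leq\dots\leq|y_{r-1}|\leq1$. So the first integral is a polynomial in $p^{-z}$ and the second is one in $p^z$. Both are therefore constant, and equal to the integrals over $K_{r-1}$. Thus (\ref{eq8}) holds in absolute value with $\tilde v,\tilde u$ on the right. If $v=E_\eta v$, then $\tilde v$ is fixed by $u^+(\OO\,{}^t\eta)$, and we conclude as before.\qed

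\medskip

Now let $\ka\in K_r$ and write
\[x=\ka e\ka^{-1}=\begin{pmatrix}A&\xi\\\eta&\al\end{pmatrix}.\]
Since $x$ is an idempotent of rank one,
\begin{equation}\label{eq9}
\xi\eta=\al A,\qquad A\xi=(1-\al)\xi,\qquad\eta A=(1-\al)\eta.
\end{equation}
We have $\|[e,x]\|=\max(\|\xi\|,\|\eta\|)$. The argument is symmetric in $\xi$ and $\eta$, so we assume $\|\xi\|\geq\|\eta\|$. Put $\Delta=p^k\|\xi\|=p^l$; we may assume $l\geq1$. Let $\fa=\OO$ if $l\leq4$ and $\fa=\fp$ otherwise, so that $\Delta'=\Delta/\Nm\fa\geq\Delta^{4/5}$.

For $t\in\OO^\times$ put $z_0(t)=1+(t-1)e$ and $z(t)=1+(t-1)x$. The element $z_0(t)$ is a product of central elements of $G$ and $H$, so it acts on $RU$ by a character. Hence $z(t)$ acts on $\ka RU$ by a character. For unit vectors $u,u'\in U$ and $v=Ru$, projecting $v$ onto the eigenspace of that character gives
\begin{equation}\label{eq10}
|\langle\ka Ru',v\rangle|^2\ll\Nm\fa\int_{(1+\fa)\cap\OO^\times}|\langle z(t)v,v\rangle|\,dt,
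\end{equation}
where $\OO$ has volume $1$. We discard the $t$ for which $|t^2-1|\leq\Delta^{-1}$, at a cost of $O(1/\Delta')$. We also discard those for which $\tau=1+(t-1)\al$ is not a unit. These occur only when $l\leq4$ and cost $O(1/p)=O(\Delta^{-1/4})$.

For the remaining $t$, put $c=(t-1)/\tau$ and $c'=(t-1)\tau/t$. From (\ref{eq9}) we obtain
\[z(t)=\mu_t\,u^+(c\xi)\,u^-(c'\eta)\,z_0(\tau^2/t),\qquad\mu_t=1+c\diag(A,1-\al).\]
The $\mu_t$ lie in $K_r$. They commute with each other, with $z_0(\OO^\times)$, and by (\ref{eq9}) with $u^+(\OO\xi)$ and $u^-(\OO\eta)$. Decompose $v=\sum_\nu v_\nu$ according to their joint eigenspaces, and put
\[S(y,y')=\sum_\nu|\langle u^+(y\xi)u^-(y'\eta)v_\nu,v_\nu\rangle|,\qquad y,y'\in\fa.\]
Each $v_\nu$ is an eigenvector of $z_0(\OO^\times)$. Conjugating by $z_0(w)$, we see that
\[|\langle z(t)v,v\rangle|\leq S(c/w,c'w)\qquad\text{for all }w\in\OO^\times.\]
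As $cc'=t+t^{-1}-2$, the map $(t,w)\mapsto(c/w,c'w)$ is at most two-to-one, with Jacobian of absolute value $|t^2-1|$. The integral of $|t^2-1|^{-1}$ over the remaining $t$ is $O(l)$. By Cauchy--Schwarz, these $t$ contribute $O(l^{1/2}\|S\|_2)$ to (\ref{eq10}), where the norm refers to the probability measure on $\fa\times\fa$.

Let $E^\vartheta$ be the spectral projections of $y\mapsto u^+(y\xi)$, indexed by the characters $\vartheta$ of $\fa$. For fixed $y'$, Parseval's identity and Cauchy--Schwarz show that the $\nu$-th term of $S$ has mean square in $y$ at most $\|v_\nu\|^2\max_\vartheta\|E^\vartheta v_\nu\|^2$. Using $z_0$ again, $\|E^\vartheta v_\nu\|$ is constant on the $\OO^\times$-orbit of $\vartheta$. If $\vartheta$ is nontrivial on $\fp^j\fa$, this orbit has at least $p^{j+1}/2$ elements. Let $E$ be the projection onto the vectors fixed by $u^+(\fp^j\fa\xi)$. Then Lemma~\ref{Lemma3} gives
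\[\|S\|_2\ll\sum_\nu\|v_\nu\|\bigl(\|Ev_\nu\|+p^{-(j+1)/2}\|v_\nu\|\bigr)\ll(p^j/\Delta')^{1/2}+p^{-(j+1)/2}.\]
Choose $j$ with $p^j\leq\Delta'^{1/2}<p^{j+1}$. We find that (\ref{eq10}) is $O(l^{1/2}\Delta^{-1/5})=O(\Delta^{-1/6})$, which completes the proof.\qed

\section{Proof of Proposition~\ref{Prop2}}

By reduction theory, every element of $GL_l(\Ad)$ has the form $\ga yc$. Here $\ga\in GL_l(F)$, the matrix $y$ is diagonal with entries in $\RR_{>0}\subset F_\infty$, and $c$ lies in a fixed compact set. The map $\ga\mapsto\ga^{-1}e\ga$ identifies $(HZ)(F)\backslash G(F)$ with the idempotents of rank one over $F$. Let $\mathcal N(g)$ be the number of these cosets for which $\ga g\in(HZ)(\Ad)\Omega^2K$.

\begin{Lemma}\label{Lemma4}
We have $\mathcal N(g)\ll\hgt(g)^r$, and consequently
\[\int_{[H]}\int_{\Omega^2}\|\Phi(h\om)\|^2\,d\om\,dh\ll\|\Phi\|_*^2.\]
\end{Lemma}

\noindent\emph{Proof.} If $\mathcal N(g)>0$, we may assume that $g\in yc\,\Omega^2K$ with $y,c$ as above for $H$. Each idempotent $x$ that we count has $y^{-1}xy$ in a fixed compact set of adelic matrices. By the choice of $\Omega$ it has $x_{rr}\neq0$, so it is determined by its last row and column. Hence $\mathcal N(g)\ll Y_+Y_-$, where $Y_\pm=\prod_i\max(1,|y_i|^{\pm1})$ in terms of the idelic norm. If at most $r/2$ of the $|y_i|$ are less than $1$, then
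\[\hgt(g)^r\gg\frac{|\det y|}{\min(1,|y_1|,\dots,|y_{r-1}|)^r}\geq\frac{Y_+}{Y_-}\,Y_-^2.\]
Otherwise at most $r/2$ of them exceed $1$, and we use ${}^tg^{-1}$. Finally, by unfolding, the double integral is $\ll\int_{[G]}\mathcal N\|\Phi\|^2$.\qed

\begin{Lemma}\label{Lemma5}
Let $Y\leq q^{1/10}$ be large. If $\Phi(g)=0$ whenever $\hgt(g)\leq Y$, then
\[\PP(\Phi,\Psi)\ll Y^{-1/(6d)}\|\Phi\|_*\|\Psi\|.\]
\end{Lemma}

\noindent\emph{Proof.} Let $h=yc\in H(\Ad)$ be such that $\Phi$ does not vanish on $h\Omega$. Then $|y_i|^{\pm1}\gg Y^{1/2}$ for some $i$ and some sign. We treat the plus sign; for the other one replaces $u^+$ by $u^-$. Let $\xi$ be a fixed, sufficiently divisible integer multiple of the $i$-th basis vector. For $1\leq j\leq J=\lfloor Y^{1/(3d)}\rfloor$ we then have
\[h^{-1}u^+(j\xi)h=\om_j\ka_j,\qquad\om_j\in\Omega,\quad\ka_j\in K.\]
Since $u^+(j\xi)$ is rational, $\Phi(h\om)=\ka_j^{-1}\Phi(h\om_j\om)$. Therefore
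\[\int_\Omega\|R^*\Phi(h\om)\|^2\,d\om\leq\frac1J\sum_{j=1}^J\int_{\Omega^2}\|R^*\ka_j^{-1}\Phi(h\om)\|^2\,d\om.\]
The element $\ka_j^{-1}\ka_{j'}$ is the finite part of $u^+((j'-j)c^{-1}\xi)$. For $j\neq j'$, the product in (\ref{eq3}) is thus $\gg J^{-d}$, and $\|R^*\ka_j^{-1}\ka_{j'}R\|\ll1/J$. By Schur's test, $\sum_j\|R^*\ka_j^{-1}v\|^2\ll\|v\|^2$ for all $v\in V$. We integrate over $h$ and apply Lemma~\ref{Lemma4} and Cauchy--Schwarz.\qed

\medskip

Let $Y$ be a small fixed power of $q$. Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is the part supported on $\hgt\leq X^3Y$. The translations occurring in $T$ change heights by a factor $O(X^2)$. So $T\Phi_2$ vanishes where $\hgt\leq Y$, and Lemma~\ref{Lemma5} gives
\begin{equation}\label{eq11}
\PP(T\Phi_2,\Psi)\ll X^BY^{-1/(6d)}\|\Phi\|_*\|\Psi\|.
\end{equation}

To treat $\Phi_1$, let $G',H',Z'$ be the adelic groups with the places dividing $\fn$ omitted. Let $\Gamma$ consist of the elements of $G(F)$ that lie in $GL_r(\OO_\fp)$ for all $\fp\mid\fn$, and let $\Gamma_H=\Gamma\cap H$. These groups act on $V$ and $U$. By weak approximation we may regard $\Phi$ and $\Psi$ as functions on $G'$ and $H'$ satisfying $\Phi(\ga g)=\ga\Phi(g)$ and $\Psi(\ga h)=\ga\Psi(h)$. Extend $f$ to $G'$ by the characteristic function of $K\cap G'$. With $\om_\Phi$ the central character of $\Phi$, put
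\[\Theta(g)=\int_{H'}\int_{Z'}\om_\Phi(z)f(z^{-1}h^{-1}g)\Psi(h)\,dz\,dh.\]
By Schur's test its $L^2$-norm on $\Gamma_HZ'\backslash G'$ satisfies $\|\Theta\|\ll\|\Psi\|$. With $\Theta'=T^*\Theta$, unfolding gives
\begin{equation}\label{eq12}
\PP(T\Phi_1,\Psi)=\int_{\Gamma Z'\backslash G'}\Bigl\langle\sum_{\ga\in(\Gamma\cap HZ)\backslash\Gamma}\ga^{-1}R\Theta'(\ga g),\,\Phi_1(g)\Bigr\rangle\,dg.
\end{equation}

We claim that the terms of the inner sum are almost orthogonal. Let $\hgt(g)\leq X^3Y$, and let $x=\ga^{-1}e\ga$ correspond to a nonzero term. At infinity, $g^{-1}xg$ has the form $\om^{-1}e\om$ with $\om\in\Omega$. At the finite places it is integral, apart from a denominator dividing $\fl^2$ for one prime $\fl$ of the amplifier. By reduction theory for $g$, after one rational conjugation all these $x$ have entries of height $O((XY)^B)$. In particular there are $O((XY)^B)$ of them.

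Two distinct ones $x,x'$ satisfy $\operatorname{tr}(xx')\neq0$, by the choice of $\Omega$. They do not commute, since distinct commuting idempotents of rank one have product zero. The product formula now gives
\[\prod_{\fp\mid\fq}\|[x,x']\|_\fp\gg(XY)^{-B}.\]
We apply (\ref{eq3}) with $\ka=\ga'\ga^{-1}$ and obtain
\[\Bigl\|\sum_\ga\ga^{-1}R\Theta'(\ga g)\Bigr\|^2\ll\bigl(1+(XY)^Bq^{-1/13}\bigr)\sum_\ga\|\Theta'(\ga g)\|^2.\]
Hence, by Cauchy--Schwarz in (\ref{eq12}),
\begin{equation}\label{eq13}
\PP(T\Phi_1,\Psi)\ll\bigl(1+(XY)^Bq^{-1/26}\bigr)\|\Theta'\|\,\|\Phi\|.
\end{equation}

It remains to bound $\|\Theta'\|^2=\langle TT^*\Theta,\Theta\rangle$. At $\fl$ the function $\Theta$ is supported on $HZ\cdot GL_r(\OO_\fl)$. In $\langle T_{\fl,\mu}\Theta,\Theta\rangle$ only the cosets that meet $HZ$ contribute. They are obtained by choosing an entry $\mu_i$ for the lower right corner, and then a coset of type $\nu=(\mu_j-\mu_i)_{j\neq i}$ in $H$. For a given $\mu_i$ their sum has the effect of replacing $\Psi$ by a unimodular multiple of
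\[\Nm\fl^{-|\nu|/2}\,T_{\fl,\nu}\Psi,\qquad|\nu|=\sum_j|\mu_j-\mu_i|.\]
Here $T_{\fl,\nu}$ is the normalized Hecke operator on $H$. For bounded $\nu$ its Satake transform has bounded coefficients and is supported in the convex hull of the permutations of $\nu$. So $\|T_{\fl,\nu}\Psi\|\ll\Nm\fl^{\theta|\nu|}\|\Psi\|$. Thus $\langle T_{\fl,\mu}\Theta,\Theta\rangle\ll\|\Psi\|^2$ for bounded $\mu$, with an extra factor $\Nm\fl^{\theta-1/2}$ if $\mu$ is not scalar. For operators at two distinct primes these factors multiply. The product of two operators at the same prime is a combination of the $T_{\fl,\mu}$ with bounded coefficients and bounded $\mu$. The amplifier contains $\gg X/\log X$ primes, so
\[\|\Theta'\|^2\ll\bigl(X^{2\theta-1}+X^{-1}\log X\bigr)\|\Psi\|^2.\]
Together with (\ref{eq11}) and (\ref{eq13}), and with $Y$ a sufficiently small power of $q$, this proves the proposition.\qed

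\section{Proof of Proposition~\ref{Prop3}}

We have $\|\Phi_\be(g)\|^2=\sum_v|\ph_v(g)|^2$, where $v$ runs over an orthonormal basis of $V$, and $\dim V\ll q^{M+\ep}$. The first bound follows from the Plancherel formula and (\ref{eq2}), provided $P(0)=0$. For the second it suffices to show that, for every unit vector $v\in V$,
\begin{equation}\label{eq14}
\int_{[G]}|\ph_v(g)|^2\hgt_0(g)^{r(1+\ep)}\,dg\ll q^{O(\ep)}\|\be\|_*^2.
\end{equation}
Indeed, the involution $g\mapsto w_r\,{}^tg^{-1}w_r$ carries $\ph_v$ to a wave packet of the same kind for $\tilde\si$ and $\overline\psi$, with $s$ replaced by $(-s_b,\dots,-s_1)$. So the other half of $\hgt$ is handled in the same way.

Bound the maximum in $\hgt_0$ by the sum over all rational lines, and unfold to $Z(\Ad)P_r(F)\backslash G(\Ad)$. Then apply Parseval's identity along the columns of $N_r$, beginning with the last one. This bounds the left side of (\ref{eq14}) by a constant times $\sum_{j=0}^{r-1}I_j$, where
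\[I_j=\iiint\bigl|(\de_j^{-1/2}\ph_{v,j})(\diag(g_1,g_2,1)\ka)\bigr|^2\,|\det g_1|^{1+\ep}\,|\det g_2|^\ep\,dg_1\,dg_2\,d\ka.\]
Here $\ka$ runs over the maximal compact subgroup of $G(\Ad)$, and
\[g_1\in GL_j(F)\backslash GL_j(\Ad),\qquad g_2\in N_{r-j-1}(\Ad)\backslash GL_{r-j-1}(\Ad).\]
The function $\ph_{v,j}$ is the constant term of $\ph_v$ along the parabolic of type $(j,r-j)$, followed by the Whittaker coefficient on $GL_{r-j}$, and $\de_j$ is the modulus character of that parabolic. By cuspidality $\ph_{v,j}=0$ unless $j=mi$ with $0\leq i<b$. We call $k<l$ a \emph{cross pair} if $k\leq i<l$.

By Langlands' formula \cite{MW}, the constant term of $E(\cdot,v,s)$ is a sum of Eisenstein series on $GL_j\times GL_{r-j}$ with parameter $ws$, formed from the intertwining operators $\mathcal M(w,s)$. The permutations $w$ that occur preserve the order within each of the two resulting blocks. In the rest of this section all $L$-, $\ga$- and $\varepsilon$-factors are those of $\si\times\tilde\si$.

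Outside $\fn\infty$, the operator $\mathcal M(w,s)$ contributes $L^\fn(s_{kl})/L^\fn(1+s_{kl})$ for each inverted pair. At $\fn$ it maps $v_0$ to a multiple of itself, by Proposition~\ref{Prop1}(i), and so it acts on $V$ by a scalar. We determine the scalar by applying the Whittaker functional to $v_0$. The Jacquet integral depends on $s$ through $Q^{-\ell(s)}$, as in (\ref{eq5}). Shahidi's local coefficient is a product of Rankin--Selberg $\ga$-factors, up to constants of bounded modulus \cite{Sh1,Sh2}. Up to such constants, the scalar is
\[Q^{\ell(ws)-\ell(s)}\prod_{\text{inverted}}\frac{L_\fn(s_{kl})}{\varepsilon_\fn(s_{kl})L_\fn(1-s_{kl})}.\]
The $\varepsilon$-factors are those of a fixed representation, so they are bounded above and below in vertical strips.

We multiply by the factors in the definition of $\ph_v$ and rename $ws$ as $s$. The term attached to $w$ becomes the integral over imaginary $s$ of
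\[\be(w^{-1}s)\,Q^{\ell(s)}\prod_{k<l}C_{kl}(s_{kl})\]
against the Eisenstein series on $GL_j\times GL_{r-j}$ with parameter $s$ formed from $\mathcal M_\infty(w,w^{-1}s)v_\infty$, $v$ and the spherical vectors. Here $C_{kl}(z)$ is one of
\[P(z)L(1+z)L_\fn(1-z),\qquad P(-z)L(-z)L_\fn(1-z)/\varepsilon_\fn(-z),\]
and the second occurs only for cross pairs. The local factors at $\fn$ were put into $\ph_v$ so that $\fn$ enters here essentially only through $L_\fn(1-z)$. By (\ref{eq2}), this is holomorphic and $O(q^\ep)$ for $\Re z\leq0$.

On a fixed finite set of types for the maximal compact subgroup, $\mathcal M_\infty$ is a quotient of Gamma factors times a rational function \cite{Ar}. In a bounded strip it has finitely many polar hyperplanes, each of the form $s_{kl}=\text{const}$, and it grows polynomially. We choose $P$ to cancel these poles and the poles of $L$ at $0$ and $1$, in the region $|\Re s_k|\leq r$. We can then move the contour to
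\[\Re s_k=-\frac{1+\ep}2\quad(k\leq i),\qquad\Re s_l=\frac{(1+\ep)j}{2(r-j)}\quad(l>i).\]
Only the $s_{kl}$ of cross pairs move, and they move to the left. The Eisenstein series become twists of unitary ones by powers of $|\det g_1|$ and $|\det g_2|$. These twists turn the weight in $I_j$ into
\[|\det g_2|^\la,\qquad\la=\ep+\frac{(1+\ep)j}{r-j}>0.\]
There are $j(r-j)/m^2$ cross pairs, so on the new contour
\begin{equation}\label{eq15}
|Q^{\ell(s)}|^2=Q^{-(1+\ep)jr/2}.
\end{equation}

We treat the differences $s_{kl}$ with $k,l>i$ by Minkowski's inequality. We treat the variables $s_1,\dots,s_i$ and the integral over $g_1$ by the Plancherel formula on $GL_j$. What remains is the integral of $|W(g_2)|^2|\det g_2|^\la$, where $W$ is the Whittaker coefficient of a unitary Eisenstein series on $GL_{r-j}$. It factors as in (\ref{eq5}), and its denominators $L^\fn(1+s_{kl})$ cancel against $C_{kl}$ up to $O(q^\ep)$.

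The unramified places contribute at most $\prod_{k,l>i}|L^\fn(1+\la+s_{kl})|\ll q^\ep$. At infinity, Lemma~\ref{Lemma1} for $GL_{r-j}$ bounds the integral by a squared Sobolev norm, which is polynomial in $s$. At $\fp\mid\fn$ the Whittaker function is invariant under the principal congruence subgroup of level $\fn$. On its support, successive Iwasawa coordinates therefore have ratio at most $|c_\fp|$. So these places contribute at most
\begin{equation}\label{eq16}
Q^{\la(r-j)(r-j-1)/2}
\end{equation}
times the squared Kirillov norm. By the unitarity of the Jacquet integral, that squared norm integrates over $\ka$ to $O(q^\ep\|v\|^2)$.

All polynomial factors in $s$ are absorbed by $\|\be\|_*$ if $B_0$ is large. Multiplying (\ref{eq15}) by (\ref{eq16}), we arrive at
\[I_j\ll q^{-j(j+1)/2+O(\ep)}\|\be\|_*^2.\]
This proves (\ref{eq14}), and completes the proofs of Proposition~\ref{Prop3} and Theorem~\ref{Th2}.\qed

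\end{document}
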